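\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\Opt}{\operatorname{Opt}}
\newcommand{\MC}{\operatorname{MaxCut}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\CM}{\widehat G}
\newcommand{\Ent}{\mathsf H}
\newcommand{\MI}{\mathsf I}
\newcommand{\cU}{\mathcal U}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\numberwithin{equation}{section}

\title[Cavity bounds on arbitrary graphs]{Cavity bounds on arbitrary graphs and the extremality of random regular instances}
\author{Claude}
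\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Give the edges of an arbitrary graph or hypergraph independent uniform signs. We prove that the optimum of the resulting signed cut or XOR problem obeys a one-step replica symmetry breaking bound that depends only on the degrees and the number of edges. No randomness or tree-likeness of the graph is needed. For example, the expected ground-state energy per spin of the three-dimensional $\pm1$ Edwards--Anderson model is at least $-1.831$. We then show that the bound is attained. If $d$ is even and $k<d\leq e^{c_0k}$, the random $d$-regular $k$-uniform hypergraph has asymptotically the largest expected optimum among all hypergraphs of maximum degree at most $d$ with the same numbers of vertices and edges. For graphs of large even degree we prove the corresponding statement for a range of exponential moments. The upper bound comes from an inequality that replaces one edge by independent fields at its endpoints. The lower bounds come from a second moment count of fixed points of the zero-temperature cavity equations.
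\end{abstract}

\maketitle

\section{Introduction}

A hypergraph $G=(V,E)$ consists of a finite vertex set and a finite family of edges, each of which is a nonempty multiset of vertices. The degree $d_v$ counts the occurrences of $v$ in edges. For $\sigma\in\{\pm1\}^V$ and $a\in E$, write $\sigma_a=\prod_{v\in a}\sigma_v$. Given signs $J\in\{\pm1\}^E$, define
\[
  \Opt(G,J)=\max_{\sigma\in\{\pm1\}^V}\sum_{a\in E}J_a\sigma_a .
\]
If $G$ is a graph and every sign is $-1$, this is $2\MC(G)-|E|$. In this paper the signs are independent and uniform, and we write $\Opt(G)$ for the resulting random variable. Thus $-\Opt(G)$ is the ground-state energy of the $\pm1$ spin glass on $G$, and $(|E|+\Opt(G))/2$ is the optimum of a Max-XOR instance with random right-hand side.

When $k$ divides $n$, let $\CM_{n,d,k}$ be the configuration model: attach $d$ half-edges to each vertex of $[n]$, and partition the half-edges uniformly at random into edges of size $k$. For random graphs of this kind, the interpolation method turns the predictions of the cavity method into upper bounds \cite{Guerra,FranzLeone,PanchenkoTalagrand,CLMS}. The method relies on the endpoints of each new edge being sampled at random, so that the error term is a quadratic form, or more generally a convex function. The same mechanism underlies the proof by Aronow and Lopatto \cite{AronowLopatto} that maximum cut and maximum bisection agree to leading order on random regular graphs. It gives no information about a prescribed graph such as a lattice.

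This raises two questions. Do the cavity bounds hold on every graph? Is the random regular instance extremal among all instances with the same degrees?

Let $S_d$ be a sum of $d$ independent uniform signs. For $y>0$, set
\[
  A_d(y)=\frac{\E e^{y|S_d|}}{(\cosh y)^d},
  \qquad
  \psi_{d,\alpha}(y)=\alpha\log\cosh y+\log A_d(y),
  \qquad
  \Lambda_d(\alpha)=\inf_{y>0}\frac{\psi_{d,\alpha}(y)}y .
\]
For even $d$, the number $\Lambda_d(d/k)$ is the one-step replica symmetry breaking value that Franz, Leone, Ricci-Tersenghi, and Zecchina predicted for random regular hypergraphs \cite{FLRZ}; see also \cite{MezardParisi}. Our first theorem shows that it is an upper bound for all hypergraphs.

\begin{theorem}\label{thm:universal}
For every hypergraph $G=(V,E)$ and every $y>0$,
\begin{equation}\label{eq:universal}
  \E e^{y\Opt(G)}\leq(\cosh y)^{|E|}\prod_{v\in V}A_{d_v}(y).
\end{equation}
In particular, if $G$ has $n$ vertices, $\alpha n$ edges, and maximum degree at most $d$, then
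\[
  \log\E e^{y\Opt(G)}\leq n\psi_{d,\alpha}(y),
  \qquad
  \E\Opt(G)\leq n\Lambda_d(\alpha).
\]
\end{theorem}

\begin{corollary}\label{cor:EA}
For every $N\geq3$, the expected ground-state energy per spin of the $\pm1$ Edwards--Anderson model on $(\mathbb Z/N\mathbb Z)^D$ is at least
\[
  -2\log_2(5/3)>-1.474\quad\text{if }D=2,
  \qquad
  2\log_23-5>-1.831\quad\text{if }D=3.
\]
\end{corollary}

In three dimensions, decomposition into cells gives $-2.204$ \cite{Wreszinski}. The first moment bound gives $-1.956$ \cite{Derrida}, which is the best earlier bound that we know of. The numerical estimate is $-1.788$ \cite{Hartmann}. The limit of large dimension is studied in \cite{EAlarge}.

The next two theorems show that \eqref{eq:universal} is sharp and that random regular instances are extremal.

\begin{theorem}\label{thm:hypergraph}
There is an absolute constant $c_0>0$ with the following property. Let $k\geq2$, and let $d$ be even with $k<d\leq e^{c_0k}$. Then, as $n\to\infty$ through multiples of $k$,
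\[
  \max_G\E\Opt(G)=\E\Opt(\CM_{n,d,k})+o(n)=n\Lambda_d(d/k)+o(n).
\]
The maximum is over all hypergraphs with $n$ vertices, $dn/k$ edges of arbitrary sizes, and maximum degree at most $d$.
\end{theorem}

\begin{theorem}\label{thm:graph}
There are absolute constants $d_0$ and $C_0$ with the following property. Let $d\geq d_0$ be even, and let $C_0\sqrt{(\log d)/d}\leq y\leq\log d$. Then, as $n\to\infty$ through even integers,
\[
  \max_G\log\E e^{y\Opt(G)}=\log\E e^{y\Opt(\CM_{n,d,2})}+o(n)=n\psi_{d,d/2}(y)+o(n).
\]
The maximum is over all $d$-regular multigraphs on $n$ vertices.
\end{theorem}

The closest earlier result for individual hypergraphs is due to Kudekar and Urbanke \cite{KudekarUrbanke}, who work in the language of sparse linear codes. Their bound amounts to replacing $A_d(y)$ by the larger quantity $2/(1+e^{-2yd})$; the first moment bound replaces it by $2$. For the maximum cut of a random regular graph, the bound $d/4+\Lambda_d(d/2)/2$ per vertex is one member of the family of interpolation bounds proved by Coja-Oghlan, Loick, Mezei, and Sorkin \cite{CLMS}.

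The hypothesis of Theorem~\ref{thm:hypergraph} forces $k$ to be large. We do not determine the extremal instances for odd $d$, or the maximizer of $\E\Opt(G)$ among graphs. For graphs, further replica symmetry breaking is expected to place the true mean slightly below $n\Lambda_d(d/2)$.

\subsection{Proof sketch}
Write $\theta=\tanh y$. Up to the factor $\cosh y$, an edge $a$ multiplies the weight of a configuration by $1+\theta J_a\sigma_a$. We make the replacement
\[
  1+\theta J_a\sigma_a
  \quad\longmapsto\quad
  \prod_{v\in a}(1+\theta\xi_{a,v}\sigma_v),
\]
where the $\xi_{a,v}$ are new independent signs. This does not decrease the expected maximal weight, whatever the rest of the system is. Indeed, only two configurations matter, namely the optimizers for $J_a=1$ and for $J_a=-1$. If they disagree on $\sigma_a$, then they disagree at some vertex of $a$, and the field at that vertex can be used to choose between them. Once every edge has been replaced, the spins decouple and \eqref{eq:universal} follows.

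For the lower bounds, we count solutions of the zero-temperature cavity equations on $\CM_{n,d,k}$. When $d$ is even, these equations close on messages in $\{\pm1\}$. Put $\psi=\psi_{d,d/k}$. We specify a family of solutions of energy $n\psi'(y)+o(n)$ whose expected size is $\exp(n(\psi(y)-y\psi'(y))+o(n))$. In the second moment, nearby pairs are controlled by showing that two solutions can differ only on a set that spans unusually many edges. Distant pairs are controlled by entropy inequalities.

Replacing constraints by independent fields is the basic idea of \cite{Guerra,FranzLeone,PanchenkoTalagrand}, and the reduction to two optimizers recalls the proof of the contraction principle \cite[Theorem~4.12]{LedouxTalagrand}. Applying the second moment method to cavity fixed points is the strategy of Ding, Sly, and Sun \cite{DSS} and of Coja-Oghlan and Panagiotou \cite{COP}. The main new step is Lemma~\ref{lem:edge}, which performs the replacement without averaging over the location of the edge.

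\subsection{Organization}
Section~\ref{sec:edge} proves Theorem~\ref{thm:universal} and Corollary~\ref{cor:EA}. Section~\ref{sec:messages} defines the cavity fixed points and computes their first moment. Section~\ref{sec:local} shows that a typical fixed point is essentially isolated and can be rounded to a spin configuration. Section~\ref{sec:pairs} estimates the number of distant pairs. Section~\ref{sec:sharp} proves Theorems~\ref{thm:hypergraph} and~\ref{thm:graph}.

\section{Replacing an edge by independent fields}\label{sec:edge}

We first prove the one-edge inequality for an arbitrary weight function, and then apply it to each edge in turn.

\begin{lemma}\label{lem:edge}
Let $\mathcal T$ be a finite nonempty set, let $W\colon\mathcal T\to[0,\infty)$, and let $f_1,\dots,f_k\colon\mathcal T\to\{\pm1\}$. Put $f=f_1\cdots f_k$. If $0\leq\theta\leq1$ and $J,\xi_1,\dots,\xi_k$ are independent uniform signs, then
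\begin{equation}\label{eq:edge}
  \E\max_{t\in\mathcal T}W(t)\bigl(1+\theta Jf(t)\bigr)
  \leq
  \E\max_{t\in\mathcal T}W(t)\prod_{i=1}^k\bigl(1+\theta\xi_if_i(t)\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Let $t_+$ and $t_-$ attain the maximum on the left for $J=1$ and $J=-1$, respectively. The left side equals
\begin{equation}\label{eq:two-point}
  \tfrac12W(t_+)\bigl(1+\theta f(t_+)\bigr)+\tfrac12W(t_-)\bigl(1-\theta f(t_-)\bigr).
\end{equation}
If $f(t_+)=f(t_-)$, this is a convex combination of $W(t_+)$ and $W(t_-)$. The right side of \eqref{eq:edge} is at least $W(t)$ for each fixed $t$, so the inequality holds.

If $f(t_+)=-f(t_-)$, then \eqref{eq:two-point} equals
\[
  \tfrac12\bigl(W(t_+)+W(t_-)\bigr)\bigl(1+\theta f(t_+)\bigr).
\]
Choose $j$ with $f_j(t_+)=-f_j(t_-)$. Let $\tau$ be the element of $\{t_+,t_-\}$ for which $\xi_jf_j(\tau)=f(t_+)$. Then $\tau$ is uniform on these two points and independent of $(\xi_i)_{i\neq j}$. Therefore
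\[
  \E\Bigl[W(\tau)\prod_{i=1}^k\bigl(1+\theta\xi_if_i(\tau)\bigr)\Bigr]
  =\bigl(1+\theta f(t_+)\bigr)\E W(\tau),
\]
which is \eqref{eq:two-point}. The maximum over $t$ is at least the value at $\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:universal}]
Let $\theta=\tanh y$, so that $e^{yx}=(1+\theta x)\cosh y$ for $x=\pm1$. Regard each edge as a set of half-edges, and let $v(i)$ be the vertex of the half-edge $i$. Give each half-edge an independent uniform sign $\xi_i$. For $B\subseteq E$, define
\[
  Q(B)=\E\max_\sigma\prod_{a\notin B}(1+\theta J_a\sigma_a)
  \prod_{a\in B}\prod_{i\in a}(1+\theta\xi_i\sigma_{v(i)}).
\]
Fix $a\notin B$ and condition on all signs that belong to other edges. Lemma~\ref{lem:edge} gives $Q(B)\leq Q(B\cup\{a\})$. Hence
\[
  \frac{\E e^{y\Opt(G)}}{(\cosh y)^{|E|}}
  =Q(\varnothing)\leq Q(E)
  =\prod_{v\in V}\E\max_{\sigma_v}\prod_{i:v(i)=v}\frac{e^{y\xi_i\sigma_v}}{\cosh y}
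  =\prod_{v\in V}A_{d_v}(y).
\]
This is \eqref{eq:universal}. For every real $s$ and a uniform sign $\xi$, one has $\E e^{y|s+\xi|}\geq e^{y|s|}\cosh y$. Thus $A_d(y)$ is nondecreasing in $d$. The remaining assertions follow from this and Jensen's inequality.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:EA}]
Here $d=2D$ and $\alpha=D$, so $e^{\psi_{d,\alpha}(y)}=\E e^{y|S_{2D}|}/(\cosh y)^D$. Take $y=\frac12\log2$. Then
\[
  \cosh y=\frac3{2\sqrt2},
  \qquad
  \E e^{y|S_4|}=\frac{15}8,
  \qquad
  \E e^{y|S_6|}=\frac94.
\]
It follows that $\psi_{4,2}(y)=\log(5/3)$ and $\psi_{6,3}(y)=\log(4\sqrt2/3)$. Dividing by $y$ gives the stated bounds.
\end{proof}

\section{Cavity fixed points}\label{sec:messages}

The rest of the paper concerns $\CM=\CM_{n,d,k}$. In this section we fix the parameters, describe the law of the messages at one vertex, and compute the expected number of fixed points with that empirical law.

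\subsection{Parameters and conventions}
Let $d$ be even, let $2\leq k<d$, and put $\alpha=d/k$ and $m=\alpha n$. For $y>0$, write
\[
  p=\frac1{1+e^{2y}},
  \qquad
  \theta=1-2p=\tanh y,
  \qquad
  \kappa=1-2\sqrt{p(1-p)}=1-\frac1{\cosh y}.
\]
Through the end of Section~\ref{sec:pairs} we assume that
\begin{equation}\label{eq:standing}
  p\geq(4d)^{-2},
  \qquad
  \kappa d\geq L\log d,
\end{equation}
where $L$ is a large absolute constant. In particular, $d\geq L$. The parameters $d,k,y$ are fixed as $n\to\infty$.

A quantity is \emph{negligible} if its absolute value is at most $d^{C-L/C}$ for an absolute constant $C$ that does not depend on $L$. The symbol $\epsilon$ denotes a nonnegative negligible quantity that may change between occurrences. Square roots of negligible quantities, and their products with fixed powers of $d$ or $1/p$, are negligible. Only finitely many such estimates occur below, and we choose $L$ so that each of them is smaller than $d^{-100}$.

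We write $\Ent$ for entropy, $\MI$ for mutual information, and $h$ for the binary entropy function, all with natural logarithms. The relative entropy between the laws on $\{\pm1\}$ with means $q$ and $r$ is $\KL(q\|r)$. Pinsker's inequality gives $\KL(q\|r)\geq(q-r)^2/2$. We also use the continuity of entropy: if two laws on an $N$-point set have total variation distance at most $t\leq1/2$, then their entropies differ by at most $t\log N+h(t)$.

\subsection{The law at one vertex}
Let $\Omega=\{\pm1\}^d$. For $w\in\Omega$, define
\[
  \|w\|=\Bigl|\sum_jw_j\Bigr|,
  \qquad
  s_i(w)=\sgn\Bigl(\sum_{j\neq i}w_j\Bigr),
  \qquad
  x_i(w)=w_is_i(w).
\]
The sum defining $s_i$ is odd, hence nonzero. We think of $w$ as the incoming messages at a vertex and of $s(w)$ as the outgoing messages.

If $\|w\|>0$, then $s_i(w)=\sgn(\sum_jw_j)$ for every $i$, and $\sum_ix_i(w)=\|w\|$. If $\|w\|=0$, then $s_i(w)=-w_i$ and $x_i(w)=-1$ for every $i$. Set $\sigma(w)=\sgn(\sum_jw_j)$ in the first case and $\sigma(w)=w_1$ in the second, and let $z(w)=\sigma(w)w$. Thus $z(w)=x(w)$ whenever $\|w\|>0$.

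Let $\mu$ be the probability measure on $\Omega$ proportional to $e^{y\|w\|}$, and let $\pi$ be the law on $\{\pm1\}$ with $\pi(-1)=p$. Since $\|w\|=|\sum_{j\neq i}w_j|+x_i(w)$, each $x_i$ has law exactly $\pi$ under $\mu$.

Write $\psi=\psi_{d,\alpha}$. Then
\begin{equation}\label{eq:psi-prime}
  \psi(y)=\log\E e^{y|S_d|}-(d-\alpha)\log\cosh y,
  \qquad
  \psi'(y)=\E_\mu\|w\|-(d-\alpha)\theta.
\end{equation}
Moreover, $\Ent(\mu)=d\log2+\log\E e^{y|S_d|}-y\E_\mu\|w\|$ and $h(p)=\log(2\cosh y)-y\theta$. These identities give
\begin{equation}\label{eq:Sigma}
  \Sigma:=\Ent(\mu)-(d-\alpha)h(p)-\alpha\log2=\psi(y)-y\psi'(y).
\end{equation}

\begin{lemma}\label{lem:vertex}
The probability $\mu(\|w\|\leq2)$ is negligible. Under $\mu$, the laws of $z(w)$ and $x(w)$ are at negligible total variation distance from $\pi^{\otimes d}$. Moreover,
\begin{equation}\label{eq:vertex-entropy}
  \bigl|\Ent(\mu)-\log2-dh(p)\bigr|\leq\epsilon,
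  \qquad
  \bigl|\Sigma-\log2+\alpha(\log2-h(p))\bigr|\leq\epsilon.
\end{equation}
\end{lemma}

\begin{proof}
Under $\mu$, the sign $\sigma(w)$ is uniform and independent of $z(w)$. The law of $z(w)$ is $\pi^{\otimes d}$ conditioned on the event that either $\sum_iz_i>0$, or $\sum_iz_i=0$ and $z_1=1$. Since $\E_\pi e^{-yz_1}=1-\kappa$, Markov's inequality and \eqref{eq:standing} give
\[
  \pi^{\otimes d}\Bigl(\sum_iz_i\leq2\Bigr)
  \leq e^{2y}(1-\kappa)^d\leq16d^{2-L}.
\]
This proves the first two assertions. The first bound in \eqref{eq:vertex-entropy} follows from $\Ent(\mu)=\log2+\Ent(z(w))$ and the continuity of entropy. The second follows from the first and \eqref{eq:Sigma}.
\end{proof}

\subsection{The first moment}
An element $u=(u^v)_{v\in[n]}$ of $\Omega^n$ assigns three signs $u_i,s_i,x_i$ to each half-edge $i$. They are the corresponding coordinates of $u^v$, $s(u^v)$, and $x(u^v)$, where $v=v(i)$. We call $u$ a \emph{fixed point} of $(\CM,J)$ if
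\begin{equation}\label{eq:fixed}
  u_j=J_a\prod_{i\in a\setminus\{j\}}s_i
  \qquad\text{for every edge $a$ and every $j\in a$}.
\end{equation}
Multiplying by $s_j$ gives an equivalent condition: on each edge $a$, the signs $x_i$ have a common value $x_a$, and
\begin{equation}\label{eq:fixed-x}
  J_a=x_a\prod_{i\in a}s_i .
\end{equation}

Choose probability measures $\mu_n\to\mu$ such that each $n\mu_n(w)$ is a multiple of $k$. Let $\cU_n$ be the set of $u\in\Omega^n$ with empirical law $\mu_n$. Every $u\in\cU_n$ has the same number $p_ndn$ of half-edges with $x_i=-1$. This number is divisible by $k$, and $p_n\to p$. By \eqref{eq:fixed-x},
\[
  \Pp(u\text{ is a fixed point})
  =2^{-m}\binom m{p_nm}\Big/\binom{dn}{p_ndn}.
\]
Since $|\cU_n|=e^{n\Ent(\mu)+o(n)}$, it follows that
\begin{equation}\label{eq:first-moment}
  \E\,\#\{u\in\cU_n:u\text{ is a fixed point}\}=e^{n\Sigma+o(n)}.
\end{equation}
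Conditional on $u$ being a fixed point, the two classes $\{i:x_i=1\}$ and $\{i:x_i=-1\}$ are partitioned into edges uniformly and independently.

\section{Local structure of fixed points}\label{sec:local}

This section identifies a sparsity property of typical fixed points. We use it twice: to round a fixed point to a spin configuration, and to bound the number of fixed points near a given one.

For $D\subseteq[n]$, define a bipartite multigraph $\Gamma(D)$ as follows. Its \emph{nodes} are the vertices in $D$ and the edges of $\CM$ that have at least two half-edges at $D$. Its \emph{links} are those half-edges, each joining its vertex to its edge. Let $g(D)$ be the number of links minus the number of nodes.

Fix $u\in\cU_n$. A vertex $v$ is \emph{soft} if $\|u^v\|\leq2$, and \emph{hard} otherwise. For large $n$, there are at most $\rho n$ soft vertices, where $\rho=2\mu(\|w\|\leq2)$ is negligible. Call $D$ \emph{dense} if it contains at most $5g(D)$ hard vertices; in particular, this requires $g(D)\geq0$. Put $\delta=d^{-65}$. We say that $u$ is \emph{good} if it is a fixed point and no dense set satisfies $\sqrt n\leq|D|\leq\delta n$.

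\begin{lemma}\label{lem:good}
Uniformly over $u\in\cU_n$, one has $\Pp(u\text{ is good}\mid u\text{ is a fixed point})\to1$.
\end{lemma}

\begin{proof}
We bound the conditional expected number of dense sets with $t_1$ soft vertices, $t_2$ hard vertices, $\ell$ links, and $b$ edge nodes. Put $t=t_1+t_2\leq\delta n$ and $g=\ell-t-b$. Since $g\geq0$ and $b\leq\ell/2$, we have $t\leq\ell\leq2(t+g)$. Also $\ell\leq dt$.

The vertices can be chosen in at most
\[
  \frac{(\rho n)^{t_1}n^{t_2}}{t_1!\,t_2!}\leq\rho^{t_1}\Bigl(\frac{2en}t\Bigr)^t
\]
ways, and the links in at most $\binom{dt}\ell\leq(ed)^\ell$ ways. The links can be divided into $b$ groups in at most $2^\ell(dt)^{\ell-b}$ ways: choose the first member of each group, and then assign the other links.

Reveal the edges containing these $\ell$ half-edges one half-edge at a time. For large $n$, each of the two classes has at least $pdn/2$ half-edges, while $\ell\leq pdn/4$. A half-edge that is not first in its group therefore joins the edge of the first member with conditional probability at most $k/(pdn/4)\leq4/(pn)$.

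Multiplying these bounds and using $16e^2d^2/p\leq d^5$, we find that the expected number is at most
\[
  \rho^{t_1}\Bigl(\frac{16e^2d^2}p\Bigr)^\ell\Bigl(\frac tn\Bigr)^g
  \leq(\rho d^{10})^{t_1}d^{10t_2}d^{-55g}
  \leq2^{-t}.
\]
The last step uses $t_2\leq5g$. There are polynomially many choices of $(t_1,t_2,\ell,b)$, and $t\geq\sqrt n$, so the sum of these bounds tends to zero.
\end{proof}

\subsection{Rounding}

\begin{lemma}\label{lem:round}
If some $u\in\cU_n$ is good, then $\Opt(\CM)\geq n\psi'(y)-o(n)$, with a deterministic error term.
\end{lemma}

\begin{proof}
Let $F=\{v:\|u^v\|=0\}$. All vertices of $F$ are soft, so $|F|\leq\rho n\leq\delta n$. Let $D$ consist of the vertices of $F$ whose components in $\Gamma(F)$ are not trees. Then $\Gamma(D)$ is the union of those components, so $g(D)\geq0$ and $D$ is dense. Hence $|D|<\sqrt n$.

Define $\sigma$ as follows. For $v\notin F$, set $\sigma_v=\sigma(u^v)$. Root each tree component of $\Gamma(F)$ at a vertex. For every other vertex $v$ of that component, set $\sigma_v=s_i$, where $i$ is the link from $v$ toward the root. Choose the spins of the roots and of $D$ arbitrarily.

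Call a half-edge $i$ a mismatch if $s_i\neq\sigma_{v(i)}$. A vertex outside $F$ has no mismatches, and a vertex of $F$ has exactly $d/2$. By \eqref{eq:fixed-x}, an edge $a$ with $j$ mismatches satisfies $J_a\sigma_a=(-1)^jx_a$. Every edge meeting $F$ has $x_a=-1$, so $J_a\sigma_a\geq x_a$ for all edges. By construction, an edge meeting $F\setminus D$ has at most one mismatch, and if it has one then $J_a\sigma_a=x_a+2$. Therefore
\[
  \sum_aJ_a\sigma_a\geq\sum_ax_a+d|F|-d\sqrt n .
\]
Summing $x_i$ over all half-edges gives $k\sum_ax_a=\sum_v\|u^v\|-d|F|$. Consequently,
\[
  \sum_ax_a+d|F|
  =\sum_v\|u^v\|-(k-1)\sum_ax_a
  =n\bigl(\E_{\mu_n}\|w\|-(d-\alpha)(1-2p_n)\bigr).
\]
By \eqref{eq:psi-prime}, this is $n\psi'(y)+o(n)$.
\end{proof}

\subsection{Nearby fixed points}

\begin{lemma}\label{lem:difference}
Let $u\in\cU_n$ and $u'\in\Omega^n$ be fixed points of the same instance. Then the set
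\[
  D=\{v(i):s_i\neq s'_i\}
\]
is dense with respect to $u$.
\end{lemma}

\begin{proof}
Each link $i$ of $\Gamma(D)$ gives two directed arcs. Call the arc from the vertex to the edge active if $s_i\neq s'_i$, and the reverse arc active if $u_i\neq u'_i$.

Suppose that a half-edge $j$ at $D$ has $u_j\neq u'_j$. By \eqref{eq:fixed}, another half-edge $i$ of the same edge has $s_i\neq s'_i$. In particular, $i$ and $j$ are both links. Next, suppose that $s_i\neq s'_i$. Then $u_j\neq u'_j$ for some other half-edge $j$ at $v(i)$. If $v(i)$ is hard, there are at least two such $j$, because the sum defining $s_i$ has absolute value at least $3$. We obtain two rules.
\begin{enumerate}
\item Every vertex of $D$ has an entering active arc, and a hard vertex has at least two.
\item If an active arc leaves a node, then an active arc enters that node along another link. At a hard vertex, at least two do.
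\end{enumerate}

By the second rule, an active arc extends backward to an infinite nonbacktracking walk. Thus every component of $\Gamma(D)$ contains a cycle. Let $\Gamma_0$ be the $2$-core of $\Gamma(D)$, obtained by repeatedly deleting leaves. Its number of links minus its number of nodes is still $g=g(D)$, and $g\geq0$. No arc in a deleted tree that points toward $\Gamma_0$ is active. A vertex outside $\Gamma_0$ therefore has at most one entering active arc, and so it is soft.

Now let $v$ be a hard vertex of degree two in $\Gamma_0$. By the first rule, both arcs of $\Gamma_0$ entering $v$ are active. By the second, neither arc of $\Gamma_0$ leaving $v$ is active. If we walk away from $v$ through nodes of degree two in $\Gamma_0$, the arcs that we traverse remain inactive. Such a walk can neither return to $v$ nor reach another hard vertex of degree two.

Hence a cycle component of $\Gamma_0$ has no hard vertices, and each maximal path of degree-two nodes has at most one. There are at most $2g$ nodes of degree at least three, and they are joined by at most $3g$ such paths. Thus $D$ contains at most $5g$ hard vertices.
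\end{proof}

Put $\delta_1=\delta/d=d^{-66}$, and define the overlap
\[
  q(u,u')=\frac1{dn}\sum_is_is'_i .
\]
Call $u$ and $u'$ \emph{close} if $q(u,u')\geq1-2\delta_1$, or if $k$ is even and $q(u,u')\leq-1+2\delta_1$.

\begin{corollary}\label{cor:close}
If $u$ is good, then at most $e^{o(n)}$ fixed points are close to $u$.
\end{corollary}

\begin{proof}
If $q(u,u')\geq1-2\delta_1$, the set $D$ in Lemma~\ref{lem:difference} has at most $\delta n$ vertices. Since $u$ is good, $|D|<\sqrt n$. This leaves $e^{o(n)}$ choices for $s'$, and $s'$ determines $u'$ by \eqref{eq:fixed}. If $k$ is even, then $-u'$ is a fixed point whenever $u'$ is, which gives the same bound for negative overlaps.
\end{proof}

\section{Distant pairs of fixed points}\label{sec:pairs}

We now express the expected number of pairs in terms of their joint empirical law. This reduces the lower bounds to a finite-dimensional inequality, for which we then prove three estimates.

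\subsection{The pair exponent}
Let $\nu$ be a probability measure on $\Omega^2$. Sample $(U,U')$ from $\nu$ and an independent uniform index $\iota\in[d]$, and set
\[
  X=x_\iota(U),
  \qquad
  X'=x_\iota(U'),
  \qquad
  T=s_\iota(U)s_\iota(U'),
  \qquad
  q=\E T.
\]
For $c=(x,x')\in\{\pm1\}^2$, let $\nu_c=\Pp((X,X')=c)$ and $q_c=\E[T\mid(X,X')=c]$, with $q_c=0$ if $\nu_c=0$. Define
\begin{equation}\label{eq:Phi}
\begin{split}
  \Phi(\nu)={}&\Ent(\nu)-(d-\alpha)\Ent(X,X')-2\alpha\log2\\
  &+\inf_{r\in(-1,1)^4}\sum_{c=(x,x')}\nu_c
  \Bigl(\alpha\log(1+xx'r_c^k)+d\KL(q_c\|r_c)\Bigr).
\end{split}
\end{equation}
The function $\Phi$ is an infimum of continuous functions, so it is upper semicontinuous.

\begin{lemma}\label{lem:pair-count}
The expected number of ordered pairs of fixed points with joint empirical law $\nu$ is at most $\exp(n\Phi(\nu)+O(\log n))$, uniformly in $\nu$.
\end{lemma}

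\begin{proof}
There are at most $e^{n\Ent(\nu)}$ pairs $(u,u')$ with this law. Fix one, and divide the half-edges into four classes according to $(x_i,x'_i)$. For both $u$ and $u'$ to be fixed points, three events must occur.

First, every edge must lie within one class. The probability of this is zero or a ratio of two multinomial coefficients. In either case it is at most
\[
  \exp\bigl(-(d-\alpha)n\Ent(X,X')+O(\log n)\bigr).
\]

Second, by \eqref{eq:fixed-x}, every edge $a$ in class $c=(x,x')$ must satisfy $\prod_{i\in a}s_is'_i=xx'$. Given the first event, the classes are partitioned uniformly and independently. The $N_c=\nu_cdn$ signs $s_is'_i$ in class $c$ are thus arranged like independent signs of mean $r_c$, conditioned to have average $q_c$. The conditioning event has probability at least $(N_c+1)^{-1}e^{-N_c\KL(q_c\|r_c)}$. The parity conditions in class $c$ therefore have probability at most
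\[
  (N_c+1)e^{N_c\KL(q_c\|r_c)}\Bigl(\frac{1+xx'r_c^k}2\Bigr)^{N_c/k}.
\]

Third, $J$ must take the values in \eqref{eq:fixed-x}, which has probability $2^{-m}$. Multiply these bounds and optimize over $r$.
\end{proof}

Call $\nu$ \emph{separated} if both of its marginals are $\mu$, if $q\leq1-2\delta_1$, and if in addition $q\geq-1+2\delta_1$ when $k$ is even.

\begin{proposition}\label{prop:criterion}
If $\Phi(\nu)\leq\Sigma$ for every separated $\nu$, then
\[
  \Pp\bigl(\Opt(\CM)\geq n\psi'(y)-o(n)\bigr)\geq e^{n\Sigma-o(n)}.
\]
\end{proposition}

\begin{proof}
Let $Y$ be the number of good elements of $\cU_n$. By \eqref{eq:first-moment} and Lemma~\ref{lem:good}, $\E Y=e^{n\Sigma+o(n)}$. By Corollary~\ref{cor:close}, close pairs contribute at most $e^{o(n)}\E Y$ to $\E Y^2$.

The other pairs have polynomially many joint empirical laws, and every limit point of these laws as $n\to\infty$ is separated. Lemma~\ref{lem:pair-count}, compactness, and upper semicontinuity show that these pairs contribute at most $e^{n\Sigma+o(n)}$. Therefore
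\[
  \Pp(Y>0)\geq\frac{(\E Y)^2}{\E Y^2}\geq e^{n\Sigma-o(n)},
\]
and Lemma~\ref{lem:round} completes the proof.
\end{proof}

\subsection{Entropy estimates}

\begin{lemma}\label{lem:estimates}
Suppose that both marginals of $\nu$ are $\mu$. Put
\[
  \eta=\frac{1-|q|}2,
  \qquad
  \omega=\frac{1-q^k}2,
  \qquad
  R=\sum_c\nu_c(q_c-q)^2.
\]
Then
\begin{align}
  \Phi(\nu)&\leq\Sigma+h(\eta)-\alpha\kappa\omega+\epsilon,
  \label{eq:large-overlap}\\
  \Phi(\nu)&\leq2\Sigma-\MI(U;U')+(d-\alpha)\MI(X;X')+\alpha\sum_c\nu_c|q_c|^k,
  \label{eq:small-overlap}\\
  \MI(U;U')&\geq\frac{q^2}2+d\,\MI(X;X')+\frac{dR}2-\epsilon.
  \label{eq:information}
\end{align}
\end{lemma}

\begin{proof}
We have $\Ent(\nu)=2\Ent(\mu)-\MI(U;U')$ and $\Ent(X,X')=2h(p)-\MI(X;X')$. Letting $r_c\to q_c$ in \eqref{eq:Phi} and using $\log(1+t)\leq|t|$ gives \eqref{eq:small-overlap}.

For the other two bounds, put $Z=z(U)$, $Z'=z(U')$, and $\tau=\sigma(U)\sigma(U')$. The tuple $(\sigma(U),\tau,Z,Z')$ determines $(U,U')$. By subadditivity and concavity of entropy,
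\[
  \Ent(\nu)\leq\log2+\Ent(\tau)+d\,\Ent(Z_\iota,Z'_\iota\mid\tau).
\]
The triples $(Z_\iota,Z'_\iota,\tau)$ and $(X,X',T)$ agree unless $\|U\|=0$ or $\|U'\|=0$. This event has negligible probability by Lemma~\ref{lem:vertex}. Hence
\begin{equation}\label{eq:pair-entropy}
  \Ent(\nu)\leq\log2+\Ent(T)+d\,\Ent(X,X')-d\,\MI(X,X';T)+\epsilon.
\end{equation}
Together with \eqref{eq:vertex-entropy}, this gives
\[
  \MI(U;U')\geq\log2-\Ent(T)+d\,\MI(X;X')+d\,\MI(X,X';T)-\epsilon.
\]
Since $\log2-\Ent(T)=\KL(q\|0)$ and $\MI(X,X';T)=\sum_c\nu_c\KL(q_c\|q)$, Pinsker's inequality yields \eqref{eq:information}.

Finally, give all four $r_c$ the same value $r$, and let $K(x,x')=(1+xx'r^k)/2$. Then
\[
  \sum_c\nu_c\KL(q_c\|r)=\MI(X,X';T)+\KL(q\|r).
\]
Substituting this and \eqref{eq:pair-entropy} into \eqref{eq:Phi}, and using \eqref{eq:vertex-entropy}, we obtain
\[
  \Phi(\nu)\leq\Sigma+\Ent(T)+d\KL(q\|r)
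  +\alpha\bigl(\Ent(X,X')-h(p)+\E\log K(X,X')\bigr)+\epsilon.
\]
Both $X$ and $X'$ have law $\pi$, so $-h(p)=\E\log\sqrt{\pi(X)\pi(X')}$. By Jensen's inequality, the expression multiplying $\alpha$ is at most
\[
  \log\sum_{x,x'}\sqrt{\pi(x)\pi(x')}\,K(x,x')
  =\log\Bigl(1-\kappa\frac{1-r^k}2\Bigr)
  \leq-\kappa\frac{1-r^k}2 .
\]
Letting $r\to q$ and noting that $\Ent(T)=h(\eta)$ proves \eqref{eq:large-overlap}.
\end{proof}

\section{Extremality of random regular instances}\label{sec:sharp}

It remains to verify the hypothesis of Proposition~\ref{prop:criterion}. For graphs, in the stated range of $y$, the estimate \eqref{eq:large-overlap} suffices. For hypergraphs we choose $y$ so that $\Sigma=0$. The required inequality is then an equality at $\nu=\mu\otimes\mu$, and a finer argument is needed near this point. In both cases we use the bound
\begin{equation}\label{eq:h-eta}
  h(\eta)\leq\eta\log(e/\eta)\leq\eta(1+66\log d)
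  \qquad\text{for }\eta\geq\delta_1 .
\end{equation}

\subsection{Graphs}

\begin{proof}[Proof of Theorem~\ref{thm:graph}]
Take $k=2$. Since $y\leq\log d$, we have $p\geq(4d)^{-2}$. Since $\kappa\geq\min(y^2,1)/3$, the second condition in \eqref{eq:standing} holds when $C_0$ and $d_0$ are large.

Let $\nu$ be separated. Then $\eta\geq\delta_1$ and $\omega=2\eta(1-\eta)\geq\eta$, while $\alpha\kappa\geq(L/2)\log d$. By \eqref{eq:large-overlap} and \eqref{eq:h-eta},
\[
  \Phi(\nu)\leq\Sigma-\eta+\epsilon\leq\Sigma.
\]
Proposition~\ref{prop:criterion} and \eqref{eq:Sigma} now give
\[
  \log\E e^{y\Opt(\CM)}\geq n\bigl(y\psi'(y)+\Sigma\bigr)-o(n)=n\psi(y)-o(n).
\]
The left side is at most the maximum in the theorem, which is at most $n\psi(y)$ by Theorem~\ref{thm:universal}.
\end{proof}

\subsection{Hypergraphs}
Set $c_0=1/(4L)$. The hypothesis of Theorem~\ref{thm:hypergraph}, which we assume from now on, reads
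\[
  4L\log d\leq k<d.
\]

\begin{lemma}\label{lem:choice}
There is a $y>0$ satisfying \eqref{eq:standing} for which $\Sigma=0$ and $\alpha\kappa\geq1/4$.
\end{lemma}

\begin{proof}
The function $\log2-h(p)$ increases continuously from $0$ to $\log2$ with $y$, and $\alpha\geq1+1/k$. Hence the conditions
\[
  \frac{\log2}2\leq\alpha\bigl(\log2-h(p)\bigr)\leq\Bigl(1+\frac1{2k}\Bigr)\log2
\]
define a compact interval of values of $y$, with equality at its endpoints. We use the standard bounds
\[
  4p(1-p)\leq\frac{h(p)}{\log2}\leq2\sqrt{p(1-p)}.
\]
On this interval, $h(p)\geq(\log2)/(2k+2)$, so $p\geq(4k+4)^{-2}\geq(4d)^{-2}$. Also
\[
  \log2-h(p)\leq\theta^2\log2\leq2\kappa\log2,
\]
so $\alpha\kappa\geq1/4$ and $\kappa d\geq k/4\geq L\log d$. Thus \eqref{eq:standing} holds throughout the interval.

By \eqref{eq:vertex-entropy}, the values of $\Sigma$ at the endpoints differ negligibly from $(\log2)/2$ and $-(\log2)/(2k)$. Since $\Sigma$ is continuous in $y$, it vanishes somewhere between them.
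\end{proof}

\begin{proposition}\label{prop:Phi}
For $y$ as in Lemma~\ref{lem:choice}, every separated $\nu$ satisfies $\Phi(\nu)\leq0$.
\end{proposition}

\begin{proof}
Let $\eta_0\in(0,1/2)$ be the absolute constant with $h(\eta_0)=1/32$.

Suppose first that $\eta\leq\eta_0$. By \eqref{eq:large-overlap},
\[
  \Phi(\nu)\leq h(\eta)-\frac\omega4+\epsilon.
\]
If $k$ is odd and $q<0$, then $\omega\geq1/2$ and the right side is negative. In all other cases, $\eta\geq\delta_1$ and
\[
  \omega=\frac{1-(1-2\eta)^k}2\geq\frac{\min(k\eta,1)}4 .
\]
By \eqref{eq:h-eta} and the choice of $\eta_0$, we have $h(\eta)\leq\min(k\eta,1)/32$. Hence $\Phi(\nu)\leq-\delta_1/32+\epsilon<0$.

Suppose now that $\eta>\eta_0$, so that $|q|<1-2\eta_0$. For each $c$, either $|q_c|\leq1-\eta_0$ or $|q_c-q|\geq\eta_0$. Therefore
\[
  \alpha\sum_c\nu_c|q_c|^k
  \leq\alpha(1-\eta_0)^k+\frac{\alpha R}{\eta_0^2}
  \leq\epsilon+\frac{dR}4,
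\]
where we used $k\geq4L\log d$. Combining this with \eqref{eq:small-overlap} and \eqref{eq:information} gives
\[
  \Phi(\nu)\leq-\frac{q^2}2-\alpha\,\MI(X;X')-\frac{dR}4+\epsilon.
\]
We may thus assume that $q$, $\MI(X;X')$, and $R$ are negligible, since otherwise the right side is nonpositive. By Pinsker's inequality, the law of $(X,X')$ is then at negligible distance from $\pi\otimes\pi$. In particular, for every $c$,
\begin{equation}\label{eq:near-product}
  \nu_c\geq\frac{p^2}2,
  \qquad
  |q_c|\leq\frac12 .
\end{equation}
We finish by bounding the last two terms of \eqref{eq:small-overlap} by multiples of $\MI(U;U')$, with no additive error.

For $x=\pm1$, let $\hat x=(x-\theta)/\sqrt{1-\theta^2}$. Under $\pi$ this has mean zero and variance one, and $\hat x^2\leq1/p$. The correlation $\gamma=\E[\hat X\hat X']$ is negligible, and
\[
  \nu_{(x,x')}=\pi(x)\pi(x')(1+\gamma\hat x\hat x').
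\]
Since $(1+t)\log(1+t)-t\leq t^2(1+|t|)/2$ for $|t|\leq1/2$, we obtain
\begin{equation}\label{eq:edge-information}
  \MI(X;X')\leq(1+\epsilon)\frac{\gamma^2}2 .
\end{equation}
Consider the function
\[
  f(w,w')=\sum_{i=1}^d\hat x_i(w)\hat x_i(w').
\]
It satisfies $|f|\leq d/p$ and $\E_\nu f=d\gamma$. Under $\mu\otimes\mu$ it has mean zero, and by Lemma~\ref{lem:vertex} its variance is
\[
  \sum_{i,j}\bigl(\E_\mu[\hat x_i\hat x_j]\bigr)^2\leq(1+\epsilon)d.
\]
The variational formula for relative entropy and the inequality $e^t\leq1+t+t^2e^{|t|}/2$ give
\[
  \MI(U;U')\geq\gamma\E_\nu f-\log\E_{\mu\otimes\mu}e^{\gamma f}
  \geq(1-\epsilon)\frac{d\gamma^2}2 .
\]
Comparing with \eqref{eq:edge-information} and using $d-\alpha=(1-1/k)d$, we conclude that
\begin{equation}\label{eq:first-term}
  (d-\alpha)\MI(X;X')\leq\Bigl(1-\frac1{2k}\Bigr)\MI(U;U').
\end{equation}

Next, $\nu_cq_c$ is the expectation of $T\1_{\{(X,X')=c\}}$ under $\nu$. The same expectation vanishes under $\mu\otimes\mu$, because $w\mapsto-w$ preserves $\mu$ and $x(w)$ and reverses $s(w)$. Pinsker's inequality therefore gives $(\nu_cq_c)^2\leq2\MI(U;U')$. By \eqref{eq:near-product},
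\begin{equation}\label{eq:second-term}
  \alpha\sum_c\nu_c|q_c|^k
  \leq\alpha2^{2-k}\sum_c\nu_cq_c^2
  \leq\frac{\alpha2^{6-k}}{p^2}\MI(U;U')
  \leq\frac1{2k}\MI(U;U').
\end{equation}
Substituting \eqref{eq:first-term} and \eqref{eq:second-term} into \eqref{eq:small-overlap} gives $\Phi(\nu)\leq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hypergraph}]
Choose $y$ as in Lemma~\ref{lem:choice}. Since $\Sigma=0$, identity \eqref{eq:Sigma} gives $\psi'(y)=\psi(y)/y\geq\Lambda_d(\alpha)$. By Propositions~\ref{prop:criterion} and~\ref{prop:Phi},
\begin{equation}\label{eq:subexponential}
  \Pp\bigl(\Opt(\CM)\geq n\Lambda_d(\alpha)-o(n)\bigr)\geq e^{-o(n)}.
\end{equation}

Generate $\CM$ from a uniform bijection between the half-edges and $[m]\times[k]$. Exchanging two values of this bijection changes at most two edges, and hence changes $\Opt$ by at most $4$. Changing one sign changes $\Opt$ by at most $2$. Reveal the bijection one value at a time, and then reveal the signs. The Azuma--Hoeffding inequality gives
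\[
  \Pp\bigl(\Opt(\CM)\geq\E\Opt(\CM)+t\bigr)\leq\exp\Bigl(-\frac{t^2}{40dn}\Bigr),
  \qquad t\geq0.
\]
Comparing this with \eqref{eq:subexponential} proves the first inequality in
\[
  n\Lambda_d(\alpha)-o(n)\leq\E\Opt(\CM)\leq\max_G\E\Opt(G)\leq n\Lambda_d(\alpha).
\]
The second holds because every realization of $\CM$ is admissible in the maximum, and the third is Theorem~\ref{thm:universal}.
\end{proof}

\end{document}
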